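\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\diam}{diam}

\title{On the prevalence of Lyapunov unstable elliptic equilibria}
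\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Arnold's conjecture on the instability of elliptic equilibria, in the sense of prevalence, for $C^r$ Hamiltonians with definite torsion in $d\ge3$ degrees of freedom, for every large finite $r$. For almost every frequency vector with entries of both signs, every $r$-jet with this frequency and definite torsion, and a prevalent remainder, the equilibrium has homoclinic orbits in each of its neighborhoods. In particular, it is Lyapunov unstable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An elliptic equilibrium of a Hamiltonian system is linearly stable. Under mild conditions, most nearby orbits lie on invariant tori and the others stay close for a very long time. Arnold nevertheless conjectured that, in three or more degrees of freedom, a typical elliptic equilibrium is Lyapunov unstable unless the quadratic part of the Hamiltonian is sign-definite.

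For non-resonant frequencies, the known results give examples or density. Douady and Le Calvez \cite{DLC} gave smooth examples, and Douady \cite{Do} showed that flat perturbations can create instability. Fayad, Marco and Sauzin \cite{FMS} built Gevrey examples with an orbit converging to the fixed point. The first real-analytic examples are due to Fayad \cite{Fa}. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} approximated integrable real-analytic Hamiltonians in at least five degrees of freedom by unstable ones. In all these works the unstable system is specially constructed. The only result about typical systems that we know is that of Kaloshin, Mather and Valdinoci \cite{KMV}, for \emph{resonant} elliptic points of four-dimensional maps under a convexity assumption. Guardia and Kaloshin \cite[\S1.3]{GK} asked whether a \emph{non-resonant} elliptic point of a \emph{prevalent} system is unstable.

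We answer this question for finitely smooth Hamiltonian flows with definite torsion, in every dimension. We obtain more than instability: almost surely, there are orbits that converge to the equilibrium in both time directions.

Such an orbit has to follow infinitely many resonances and cross infinitely many strong double resonances. The theorems on Arnold diffusion for convex systems \cite{BKZ,Ch,CX,KZ,Mar} deal with finitely many resonances. They hold on cusp-residual sets, where the admissible size of the perturbation depends on its shape in an uncontrolled way. Near an equilibrium this size cannot be chosen, because the Hamiltonian is given and every scale must be crossed. The accumulation on KAM tori in \cite{GK} does involve all scales, but it is obtained for a dense set of perturbations.

Our proof is variational and uses no normally hyperbolic cylinders. It has a qualitative part and a quantitative part.

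The qualitative part connects nearby cohomology classes. We do not try to show that the barrier functions of all classes are non-degenerate at once. We fix two classes at distance $\delta$ and show that they fail to be connected with probability $O(\delta^2)$. Subdivision then gives probability one. No regularity of weak KAM solutions with respect to the class is needed, so the dimension plays no role. The argument applies when Mather's $\alpha$-function has a flat, or when the Ma\~n\'e set misses a torus of codimension two.

The quantitative part shows that one of these two alternatives holds at every point of a resonant path leading to the equilibrium. It uses only $C^0$ information on minimizers of the slow mechanical systems. That information fails with a probability which is summable over the scales.

Several ingredients come from earlier work. Changing the class by a form that is closed near the minimizers is Mather's idea \cite{Mat}. Isolated minimal homoclinics are used as in Cheng--Yan \cite{CY} and Bernard \cite{Be02,Be08}. Lemma~\ref{lem:generic} is a measure-theoretic version of theorems of Ma\~n\'e \cite{Man} and Bernard--Contreras \cite{BC}, and Lemma~\ref{lem:cont} is essentially in \cite{Be10}. A zigzag of resonances converging to a Diophantine frequency appears in \cite{GK}.

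\section{Main statements}

\subsection{Functional setting}
Write $z=(q,p)\in\R^{2d}$ and $I_j=(q_j^2+p_j^2)/2$. Let $\cF^r$ be the Banach space of $C^r$ functions on the closed unit ball whose $r$-jet at the origin vanishes. Every $C^r$ Hamiltonian is uniquely $H_0+F$, where $H_0$ is a polynomial of degree at most $r$ and $F\in\cF^r$.

A Borel subset of a Banach space is \emph{prevalent} \cite{HSY} if some compactly supported probability measure gives full measure to all its translates. Prevalent sets are dense and stable under countable intersection. In finite dimension they are the sets of full Lebesgue measure. We let $\Omega=[-1,1]^{\mathbb N}$, with the product topology and the product of the uniform probabilities.

A vector $\omega\in\R^d$ is of \emph{Roth type} if $\inf_{m\in\Z^d\setminus0}|m|^\tau|m\cdot\omega|>0$ for every $\tau>d-1$. Almost every vector is of Roth type. If $H_0=\omega\cdot I+O(|z|^3)$ with such an $\omega$, its Birkhoff normal form begins with $\omega\cdot I+\frac12 \mathsf QI\cdot I$. The \emph{torsion is definite} if $\mathsf Q$ is positive or negative definite on $\omega^\perp$. This is a non-empty open condition on the terms of degree three and four. It is the quasi-convexity condition of Nekhoroshev theory.

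\subsection{Lyapunov instability for elliptic equilibria}
The origin is \emph{Lyapunov unstable} if it has a neighborhood which is left, in positive time, by orbits starting arbitrarily close to the origin.

\begin{thmx}\label{thm:A}
For every $d\ge3$ there is $r_0$ such that the following holds for all integers $r\ge r_0$. Let $H_0=\omega\cdot I+O(|z|^3)$ be a polynomial with definite torsion, where $\omega$ is of Roth type and has entries of both signs. Then the origin is Lyapunov unstable for $H_0+F$, for a prevalent $F\in\cF^r$.

More precisely, there are $f_i\in\cF^r$ with $\sum\|f_i\|_{C^r}<\infty$ such that, for \emph{every} $F\in\cF^r$ and almost every $t\in\Omega$, the Hamiltonian
\[
H_0+F+\sum_it_if_i
\]
has, in every neighborhood of the origin, a non-constant orbit converging to the origin in both time directions.
\end{thmx}

The sign condition is necessary, by conservation of energy. So is the condition $d\ge3$, by the isoenergetic KAM theorem. The whole $r$-jet is kept fixed, and no non-degeneracy is required of $F$.

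The theorem does not settle every form of Arnold's conjecture. Definite torsion is needed for the variational method. Finite smoothness is used for compactly supported perturbations and for the estimates of Section~\ref{sec:slow}. We make no claim about the $C^\infty$ or analytic categories, or about Baire genericity.

\subsection{Lyapunov instability for elliptic periodic orbits}
Now let $z\in\R^{2n}$ and $s\in\R/2\pi\Z$. Let $\cF^r_{\rm per}$ be the space of $C^r$ functions with $\partial_z^a\partial_s^jF=o(|z|^{r-|a|})$ for $|a|+j\le r$, with the corresponding weighted supremum norm.

\begin{thmx}\label{thm:B}
Let $n\ge2$ and $r\ge r_0(n+1)$. Let $H_0(z,s)=\omega\cdot I+O(|z|^3)$ be smooth and $2\pi$-periodic in $s$. Assume that $(\omega,1)$ is of Roth type and that the matrix $\mathsf Q$ of the normal form is definite. Then the conclusions of Theorem~\ref{thm:A} hold in $\cF^r_{\rm per}$.
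\end{thmx}

There is no sign condition here. The case $n=2$ is the flow version of the four-dimensional maps in the question of \cite{GK}.

\subsection{Organization of the paper}
Section~\ref{sec:AB} reduces both theorems to Theorem~\ref{thm:C}, a statement in action-angle variables. Section~\ref{sec:C} deduces Theorem~\ref{thm:C} from its qualitative and quantitative parts, Theorems~\ref{thm:soft} and~\ref{thm:path}. Section~\ref{sec:generic} contains the basic probability estimate and the shadowing argument. Theorems~\ref{thm:soft} and~\ref{thm:path} are proved in Sections~\ref{sec:soft} and~\ref{sec:slow}. The appendices contain four lemmas on minimizers and the construction of the resonant path.

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

\subsection{A time-periodic system on a cone}
From now on $n=d-1\ge2$, $\T=\R/\Z$, $\theta=(x,s)\in\T^n\times\T$ and $y\in\R^n$. The variable $s$ is the time. For $m\in\R^d$ we write $m=(\bar m,m_d)$.

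Let $h(y)$ be smooth near $0$ with $D^2h(0)>0$. Put $\nu(y)=(\nabla h(y),1)$ and assume that $\nu(0)$ is of Roth type. Let $\Gamma\subset\R^n\setminus0$ be an open convex cone.

A \emph{system of probes} is a sequence of smooth functions $g_i(\theta,y)$, supported where $y\in\Gamma$ and $|y|\asymp\eps_i$, such that
\[
\sum_i\eps_i^{-r/2}\|g_i(\theta,\eps_iy)\|_{C^r}<\infty .
\]
Put $g_t=\sum t_ig_i$. A \emph{family over $h$} is a family of Hamiltonians $G_t=\mathsf G(\theta,y,g_t(\theta,y))$, defined for small $y\in\Gamma$, where $\mathsf G$ is $C^r$ with non-vanishing derivative in its last argument. We require that, uniformly in $t$,
\begin{gather}
G_t=h(y)+R_t(\theta,y)+O(|y|^{r-1}),\qquad R_t=R_0+\lambda(y)g_t,\label{eq:fam1}\\
\|R_t(\theta,\eps y)\|_{C^r}+\|(G_t-h)(\theta,\eps y)\|_{C^r}\le C\eps^{r/2}\quad\text{on }\{y\in\Gamma,\ 1\le|y|\le2\},\label{eq:fam2}
\end{gather}
where $\lambda$ is smooth and $\lambda(0)\neq0$.

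\begin{thmx}\label{thm:C}
Let $r\ge r_0(d)$. There is a system of probes, depending only on $h$, $\Gamma$ and $r$, with the following property. For every family over $h$ and almost every $t$, the Hamiltonian $G_t$ has orbits with $y(s)\in\Gamma$ for all $s$, with $\sup|y(s)|$ arbitrarily small, and with $y(s)\to0$ as $s\to\pm\infty$.
\end{thmx}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B} assuming Theorem \ref{thm:C}}
A local symplectic change of variables, depending only on $H_0$, turns $H_0+F$ into $N(I)+\widetilde F$, where $\widetilde F$ has zero $r$-jet. We use polar coordinates $(\theta,I)$, with angles rescaled to period one. On compact subsets of the open positive orthant, $\widetilde F(\theta,\eps I)=O(\eps^{r/2})$ in $C^r$.

Put $y=\bar I$ and write $\{N=0\}$ as $I_d=-h(y)$. Then $\nu(0)=\omega/\omega_d$, and $D^2h(0)$ is definite. By the sign condition, there is a cone $\Gamma$ on which $y_1,\dots,y_n$ and $-h(y)$ are all bounded below by a positive multiple of $|y|$, for small $y$.

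Let $f_i$ be $g_i$ times a cutoff in $I_d/\eps_i$ which equals one near $I_d=-h(y)$. In Cartesian variables $\sum\|f_i\|_{C^r}<\infty$. By the implicit function theorem, the zero level of $N+\widetilde F+\sum t_if_i$ over $\Gamma$ is $I_d=-G_t(\theta,y)$, where $G_t$ is a family over $h$ with $\lambda=1/\partial_{I_d}N$. The orbits on this level, parametrized by $\theta_d$, are the orbits of $G_t$. If $D^2h(0)<0$ we first replace $I$ by $-I$, which preserves unparametrized orbits.

Theorem~\ref{thm:C} now gives the homoclinic orbits, and these imply instability. Instability is a Borel condition, being a countable union of $G_\delta$ conditions. The law of $\sum t_if_i$ has compact support. This proves Theorem~\ref{thm:A}.

For Theorem~\ref{thm:B}, the time-periodic Birkhoff normal form gives directly a family over $h=N$, with $y=I$ and $\lambda=1$. \qed

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

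\subsection{Variational setting}
Extend $h$ to a uniformly convex function which is quadratic at infinity. Cut off $G_t-h$ so that it is supported in a small part of $\Gamma$ and is unchanged near $0$ in a smaller cone, which we again call $\Gamma$. We obtain Tonelli Hamiltonians, with Lagrangians $L=L_t$. Curves are parametrized by $s$. For $c\in\R^d$ put
\[
A_c(\gamma)=\int_\gamma L\,ds-c\cdot\Delta\theta ,
\]
where $\Delta$ denotes the increment along a lift of $\gamma$. The set of $c$ such that $A_c\ge0$ on all closed curves is the convex set $\cK=\{c_d\le-\alpha(\bar c)\}$, where $\alpha$ is Mather's function. We identify $\cC=\partial\cK$ with $\R^n$ through $c\mapsto\bar c$.

We only consider classes with $\eps=|\bar c|$ small and $\bar c$ in a closed subcone of $\Gamma$. Comparison with constant functions gives $|\alpha(\bar c)-h(\bar c)|\le C\eps^{r/2}$. An orbit is \emph{localized} if $|y-\bar c|\le C\eps^2$ along it. It is then an orbit of the original system. Long orbit segments of bounded action are localized, by Lemma~\ref{lem:loc}.

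Let $c\in\cK$, and let $\fm_c(\theta,\theta')$ be the infimum of $A_c$ over curves of duration at least one from $\theta$ to $\theta'$ in $\T^d$. A function $v$ on $\T^d$ is \emph{dominated} if $\Delta v\le A_c$ on all curves, and a curve \emph{calibrates} $v$ if equality holds. The \emph{Ma\~n\'e set} $\cN(c)$ is the union in phase space of the orbits whose long arcs, from $\theta$ to $\theta'$, have action $\fm_c(\theta,\theta')$. The \emph{Aubry set} $\cA(c)$ is defined in the same way with $-\fm_c(\theta',\theta)$. The relation $\fm_c(\theta,\theta')+\fm_c(\theta',\theta)=0$ divides it into \emph{static classes}. We use the following standard facts \cite{Be02,Be08,Mas}.

\begin{itemize}
\item[(W1)] The functions $\fm_c$ are uniformly bounded and Lipschitz. Dominated functions exist, and $A_c\ge-C$ on all curves.
\item[(W2)] The sets $\cA(c)\subset\cN(c)$ are compact, and are non-empty exactly when $c\in\cC$. An orbit lies in $\cN(c)$ if and only if it calibrates some dominated function. A half-orbit of bounded action accumulates on the support of a minimizing measure. These measures are supported in $\cA(c)$, and each static class carries an ergodic one.
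\item[(W3)] Suppose that there is only one static class, and let $a$ be a point of it. Then $\cN(c)=\cA(c)$. The functions $v_c^-=\fm_c(a,\cdot)$ and $v_c^+=\fm_c(\cdot,a)$ are independent of $a$ up to constants. The least action from $\theta$ to $\theta'$ with duration in $[T,T']$ tends uniformly to $v_c^+(\theta)+v_c^-(\theta')$, as $T'\to\infty$ and then $T\to\infty$.
\item[(W4)] If $c$ is in the relative interior of a convex subset of $\cC$, then $\cA(c)\subset\cA(c')$ for all $c'$ in that subset. The same inclusion holds for the sets of minimizing measures.
\end{itemize}

We include among the probes the members of smooth partitions of unity of arbitrarily small mesh on compact sets exhausting $\T^d\times\Gamma$ near $y=0$, multiplied by very small positive constants. We call these the \emph{local probes}. The other probes are defined in Section~\ref{sec:slow}.

\begin{lem}\label{lem:generic}
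There is a translate $\mathcal Q$ of $\Q^n$ such that, for almost every $t$:
\begin{enumerate}
\item every class in $\cC$ has finitely many static classes;
\item every class in $\cC$ over $\mathcal Q\cup\Q^n$ has a unique minimizing measure;
\item no class over $\mathcal Q$ is an endpoint of a maximal non-trivial segment of $\cC$ with rational direction.
\end{enumerate}
\end{lem}

The classes in $\cC$ over $\mathcal Q$ are called \emph{grid classes}.

\subsection{Links and good classes}

\begin{defn}
A \emph{link} from a grid class $c_1$ to a grid class $c_2$ is a localized orbit segment $\gamma:[s_-,s_+]\to\R^d$ which is a strict local minimizer, in the uniform topology and with free endpoints, of
\begin{equation}\label{eq:link}
v^-_{c_1}(\gamma(s_-))+c_1\cdot\gamma(s_-)+\int_\gamma L\,ds-c_2\cdot\gamma(s_+)+v^+_{c_2}(\gamma(s_+)).
\end{equation}
A class in $\cC$ is \emph{good} if it has a neighborhood in which every ordered pair of grid classes is joined by a finite chain of links, through classes lying over the segment between them.
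\end{defn}

\begin{prop}\label{prop:shadow}
Let $(c_i)_{i\in\Z}$ be grid classes with a link from $c_i$ to $c_{i+1}$ for each $i$. Then there are an orbit and a subdivision of $\R$ into consecutive intervals, such that the orbit is localized near $c_i$ on the $i$-th interval.
\end{prop}

Let $\Lambda\subset\Z^d$ be a saturated lattice of rank two whose real span $\Pi$ projects isomorphically onto a plane $\bar\Pi\subset\R^n$. A basis $e_1,e_2$ of $\Lambda$ defines the \emph{slow angles} $\varphi=(e_1\cdot\theta,e_2\cdot\theta)\in\T^2$.

Let $\cP$ be a translate of $\bar\Pi$. The \emph{slices} over $\cP$ are the non-empty sets $\cK\cap(c+\Pi)$ with $\bar c\in\cP$. Exactly one of them, the \emph{face}, is contained in $\cC$. The relative interiors of the others lie in the interior of $\cK$. We call $\cP$ \emph{regular} if:
\begin{itemize}
\item it contains a rational point;
\item its face is two-dimensional;
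\item the Aubry set of the interior classes of the face is mapped by $\varphi$ into a finite union $D$ of open disks with disjoint closures.
\end{itemize}
By Lemma~\ref{lem:generic}(2) and (W4), these interior classes then have a single static class.

\begin{thm}\label{thm:soft}
For almost every $t$ the following holds.
\begin{enumerate}
\item[(a)] Every class interior to a segment of $\cC$ with rational direction is good.
\item[(b)] Let $c\in\cC$ lie over a regular plane $\cP$, and assume that
\begin{equation}\label{eq:hole}
\varphi(\cN(c))\cup\overline D\ne\T^2 .
\end{equation}
Then $c$ has a neighborhood $\cV$ with the following property. Suppose that $c^0,c^1\in\cV$ lie on the relative boundary of a slice over $\cP$, and that their midpoint lies in its relative interior. Then $c^0$ is good.
\end{enumerate}
\end{thm}

\subsection{A resonant path}
For $k\in\Z^d$ let $S_k=\{y:k\cdot\nu(y)=0\}$. The \emph{$k$-fibre} of $y\in S_k$ is the set of classes of $\cC$ over $y+\tau\bar k$, where $\tau$ minimizes $\alpha(y+\tau\bar k)+\tau k_d$. It is a point or a segment parallel to $k$. It lies within $C|y|^{r/4}$ of $y$, and is upper semicontinuous in $y$.

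\begin{thm}\label{thm:path}
There are a system of probes, and a path in $\Gamma$ tending to $0$ and made of consecutive arcs $Y_j\subset S_{k_j}$, with the following properties. For every family over $h$, almost every $t$ and all large $j$:
\begin{enumerate}
\item the class over the common endpoint of $Y_j$ and $Y_{j+1}$ is interior both to its $k_j$-fibre and to its $k_{j+1}$-fibre, and these fibres are non-trivial segments;
\item if the $k_j$-fibre of $y\in Y_j$ is a point $c$, then near $y$ the arc $Y_j$ lies in a regular plane whose lattice contains $k_j$, and \eqref{eq:hole} holds.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm:C}}
We attach to each $y\in Y_j$ a connected set $\mathcal G(y)$ of good classes, close to its fibre.

If the fibre is a non-trivial segment, let $\mathcal G(y)$ be its relative interior. It is good by Theorem~\ref{thm:soft}(a). We show in \S\ref{ss:setting} that the corresponding Aubry set has a neighborhood on which the class $k_j$ vanishes. By Lemma~\ref{lem:strict}, all classes of $\cC$ near a point of $\mathcal G(y)$ are then interior to segments parallel to $k_j$. So $\mathcal G(y')$ meets a connected good neighborhood of that point, for $y'$ near $y$.

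If the fibre is a point $c$, take a small parallelogram around $\bar c$ in the regular plane. Choose it foliated by segments parallel to $\bar k_j$, each containing its fibre in its interior. Let $\mathcal G(y)$ consist of the points of the parallelogram that come strictly before the fibre of their segment. This set is connected. It is good by Theorem~\ref{thm:soft}(b), where $c^1$ is the second point of $\cC$ on $c^0+\R k_j$.

The first endpoint $c^0$ of a non-trivial fibre in the parallelogram is also good. If the fibre meets the relative interior of its slice, take for $c^1$ the other endpoint. Otherwise the fibre is an edge of the slice, and we take $c^1$ on the boundary just past the other endpoint.

In both cases $\mathcal G(y')$ and $\mathcal G(y)$ are joined by a path of good classes close to the fibre of $y$, for $y'$ near $y$. By compactness and Theorem~\ref{thm:path}(1), there is a path of good classes tending to $0$. Hence there is a sequence of grid classes tending to $0$ whose consecutive terms are joined by chains of links in both directions. We run through a tail of this sequence outwards and then inwards, and apply Proposition~\ref{prop:shadow}. \qed

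\section{Generic minimizers and shadowing: proofs of Lemma \ref{lem:generic} and Proposition \ref{prop:shadow}}\label{sec:generic}

All our probability estimates come from the next lemma. It says that a random minimization problem rarely has several independent almost minimizers. We apply it to $p$ of the coordinates $t_i$, with the others fixed, and then use Fubini's theorem.

\begin{lem}\label{lem:ties}
Let $E\subset[-1,1]^p$, $f:E\to\R$ and $B\ge1$. Suppose that for each $t\in E$ there are vectors $v_0,\dots,v_p$ of norm at most $B$, such that the matrix $(v_i-v_0)_{i\ge1}$ has least singular value at least $\rho$ and
\[
f(t')\le f(t)+\delta+v_i\cdot(t'-t)+B|t'-t|^2\qquad(t'\in E,\ 0\le i\le p).
\]
Then $E$ has outer measure at most $(C_pB\delta/\rho^2)^p$.
\end{lem}

\begin{proof}
Subtracting $B|t|^2$ from $f$ removes the quadratic term. The inequality then holds for all vectors in the convex hull of the modified $v_i$. This hull contains a ball of radius $2\rho'=\rho/C_p$, whose center $v_t$ satisfies $|v_t|\le C_pB$.

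Suppose that $|v_t-v_{t'}|\le\rho'$, and put $u=(t'-t)/|t'-t|$. Add the inequality at $t$ for $v_t-\rho'u$ to the inequality at $t'$ for $v_{t'}+\rho'u$. This gives $\rho'|t-t'|\le2\delta$. So $E$ is covered by $(C_pB/\rho)^p$ sets of diameter $2\delta/\rho'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:generic}]
The number $-\alpha_t(\bar c)$ is the minimum of $\int(L_t-\bar c\cdot\dot x)$ over closed probability measures, and these measures do not depend on $t$. The derivative $\partial_{t_i}L_t$ is $g_i$ times a continuous non-vanishing factor which is independent of $i$.

Suppose that a class has $p+1$ ergodic minimizing measures. They are localized and linearly independent. So there are $p$ local probes for which the gradients of their actions satisfy the non-degeneracy condition of Lemma~\ref{lem:ties}, with some rational $\rho$ and $B$. There are countably many choices of probes, $\rho$ and $B$, and we fix one.

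For fixed $\bar c$, take $p=1$ and let $\delta\to0$. This gives (2). For $\bar c$ in a compact set, the measures are $C\delta$-minimizing for a point of a $\delta$-net. The probability is therefore $O(\delta^{p-n})$, and $p=n+1$ gives (1).

For each $t$ and each rational direction, the endpoints in (3) meet every line of $\R^n$ in the projected direction at most twice. So they form a null set, and by Fubini's theorem almost every translate of $\Q^n$ satisfies (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
By Tonelli's theorem, the $i$-th link has a small closed uniform neighborhood on whose boundary \eqref{eq:link} exceeds its minimum by some $\kappa_i>0$. Choose $[T_i,T_i']$, with $T_i\ge|\bar c_i|^{-6}$, so that the error in (W3) for $c_i$ is less than $\frac15\min(\kappa_{i-1},\kappa_i)$.

Consider curves in $\T^d$ made of one piece in each of the neighborhoods with $|i|\le N$, joined by arcs with durations in $[T_i,T_i']$. We minimize the sum of the functionals \eqref{eq:link}, in which each term $v^+_{c_i}+v^-_{c_i}$ between two pieces is replaced by the $c_i$-action of the joining arc. No piece of a minimizer lies on the boundary of its neighborhood, since replacing it by the link would lower the sum.

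Under small variations with fixed ends, the sum equals $\int L\,ds$ plus a constant. So the minimizer is an orbit. Its joining arcs have bounded action, hence are localized. The bounds on the durations do not depend on $N$, and we take a limit as $N\to\infty$.
\end{proof}

\section{Links between nearby classes: proof of Theorem \ref{thm:soft}}\label{sec:soft}

The idea is to force the orbit from $c_1$ to $c_2$ to follow, for a while, the minimizers of a third class $c^1$. It then passes through a region where the probes change its action but do not change the Aubry sets of $c_1$ and $c_2$.

\subsection{A common setting for the two cases}\label{ss:setting}
Fix $t^0$ satisfying Lemma~\ref{lem:generic}, and let $c^0$ be a class as in (a) or (b) for this parameter.

\smallskip\noindent\textit{Case (a).} Let $e$ be a primitive integer vector along the segment, and let $\Pi=\R e$. Let $c=c^1$ be the last point of the maximal segment in the direction $e$. Choose $\sigma>0$ such that $c^\circ=c^0-\sigma e$ is interior to the segment.

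Let $v_\pm$ be dominated for $c^\circ\pm\sigma'e$, with $\sigma'>0$ small. Consider the map
\[
e\cdot\theta+(v_+-v_-)/2\sigma':\T^d\to\T .
\]
Along a curve, $2\sigma'$ times its increment is the difference of the two non-negative numbers $A_{c^\circ\pm\sigma'e}-\Delta v_\pm$. On a closed curve their sum is $2A_{c^\circ}$. Hence the map is constant on each static class of $c^\circ$. Let $\cU$ be the preimage, under a smooth approximation of the map, of the complement of a closed arc that avoids these finitely many values.

\smallskip\noindent\textit{Case (b).} Choose a primitive $e\in\Lambda$ and $\sigma>0$ such that $c^\circ=c-\sigma e$ is in the relative interior of the slice of $c$. Put $\cU=\varphi^{-1}(D)$. The neighborhood $\cV$ will be taken small.

\smallskip
Let $X=\R^d/(\Z^d\cap e^\perp)$ and $\phi=e\cdot\theta:X\to\R$. Let $\tau$ be the deck transformation with $\phi\circ\tau=\phi+1$. In both cases:
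\begin{itemize}
\item classes in $\Pi$ are represented by closed forms vanishing on $\cU$, and the lift of $\cU$ to $X$ has bounded components;
\item $c^1+\iota e\notin\cK$ for all $\iota>0$;
\item $c^0-\sigma e$ and $c^1-\iota e$, for $0<\iota\le\sigma$, lie in $\cK$, and their Aubry sets are empty or lie over $\cU$.
\end{itemize}
Moreover,
\begin{equation}\label{eq:off}
\cA(c^0)\cap\cN(c^1)\subset\cA(c^1-\sigma e).
\end{equation}
In case (a) this follows from (W4). In case (b), an orbit in the intersection minimizes both $A_{c^0}$ and $A_{c^1}$, so it lies in the Ma\~n\'e set of the midpoint. That set is empty unless the slice is the face, and then it equals $\cA(c^1-\sigma e)$ by (W3) and (W4).

Let $\iota>0$ be small. Let $\zeta$ be a closed form of class $w=c^1-\iota e-c^0$ which vanishes on $\cU$ and depends linearly on $w$. Let $\beta$ be a $1$-form on $X$, also linear in $w$, such that
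\[
\beta=0\ \text{ over }\cU\text{ and on }\{\phi\le-C_0\},\qquad\beta=\zeta\ \text{ on }\{\phi\ge C_0\}.
\]
In case (a) we take $\beta$ exact. In case (b) the slow angles map $X$ to a cylinder. By \eqref{eq:hole} there is a closed disk in $\T^2$ disjoint from $\overline D\cup\varphi(\cN(c))$. We take $\beta$ closed outside the preimage of one lift of this disk, which we call the \emph{tube}. This is possible because a closed form on a punctured cylinder can have arbitrary periods at the two ends.

Below, $t$ satisfies Lemma~\ref{lem:generic}, and $c_1,c_2$ are grid classes for $t$. We assume that $(t,\bar c_1,\bar c_2)$ lies in a neighborhood of $(t^0,\bar c^0,\bar c^0)$ which is small depending on $\iota$. The constants $C$ depend neither on $\iota$ nor on $\cV$. Let $a_i$ be the lexicographically first point of the projected Mather set of $c_i$, in $[0,1]^d$.

\subsection{Two value functions}
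Put $A^\beta=A_{c_1}-\int\beta$. Let $\chi=\chi_0(\theta)\sqrt{1+|\dot x|^2}$, where $\chi_0\ge0$ vanishes near $\cA(c^\circ)$ and equals one outside a compact subset of $\cU$. Lemma~\ref{lem:strict}, applied at $c^1-\iota e$ and at $c^\circ$, gives
\[
c_1+w\in\cK,\qquad A_{c_1}+\sigma\Delta\phi\ge2\kappa\int\chi-C .
\]
In case (b) we have $|\int\beta|\le\kappa\int\chi$ when $\cV$ and $\iota$ are small. In case (a), $w$ is a positive multiple of $e$, so $\int\beta\le C(1+(\Delta\phi)^+)$. Thus every curve in $X$ satisfies
\begin{equation}\label{eq:low}
A^\beta\ge\kappa\int\chi+\sigma(\Delta\phi)^--C\bigl(1+(\Delta\phi)^+\bigr),\qquad A^\beta\ge-C .
\end{equation}
For the second inequality, cut the curve into an initial arc in $\{\phi\le-C_0\}$, an arc with $\Delta\phi\le2C_0$, and a final arc in $\{\phi\ge C_0\}$. Then apply (W1) to $c_1$ and $c_1+w$. By \eqref{eq:low}, the arcs of a curve of bounded action have bounded action, and $\phi$ decreases by at most a bounded amount along them.

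Let $W(z)$ be the infimum of $A^\beta$ over curves that end at $z$ and start at a lift of $a_1$ in $\{\phi\le-C_1\}$, where $C_1$ is a large constant. By the previous remark, $W=v^-_{c_1}$ where $\phi$ is sufficiently negative. Lemma~\ref{lem:cross} for $c^1$ provides competitors which show that $W\le C$ on $\{\phi\le2/\iota\}$. For $|\phi(z)|\le\iota^{-1/2}$ define
\[
\Phi^-(z)=\min_{j\in\Z}\Bigl(W(\tau^jz)+\sqrt\iota\,|j-1/\iota|\Bigr).
\]
The optimal $j$ is within $C\iota^{-1/2}$ of $1/\iota$. So $\Phi^-$ is uniformly bounded and Lipschitz, is dominated for $A_{c_1}-\int\zeta$, and satisfies $|\Phi^-\circ\tau-\Phi^-|\le\sqrt\iota$.

Loops at $a_1$ of small action have $\Delta\phi\ge0$, because $c_1-\sigma e\in\cK$. We may prepend such loops to a competitor. So we can take almost optimal curves for $\Phi^-(z)$ which are arbitrarily long and minimize $A^\beta$ with fixed ends. Their speeds are bounded. Their limits are half-infinite curves calibrating $W$, which we call the \emph{backward rays} of $z$.

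\begin{lem}\label{lem:rays}
If $\cV$, $\iota$ and the neighborhood are small enough, the backward rays avoid the tube and are localized orbits of $L$.
\end{lem}

\begin{proof}
Fix a large $J$. We claim that every arc of duration $2J$ of an almost optimal curve has $c$-action within $1/J$ of $\fm_c$, both computed at $t^0$.

Suppose not. Replace the arc by a curve with the same ends in $\T^d$ and with $c$-action smaller by $1/2J$. Its duration and speed can be bounded in terms of $J$. Translate the rest of the curve accordingly, by $\tau^i$ with $|i|\le C_J$. The penalty in $\Phi^-$ changes by at most $C_J\sqrt\iota$.

In case (a), $A^\beta$ changes by the difference of the $(c_1+w)$-actions of the two arcs, and $c_1+w$ is close to $c$. In case (b) it changes by the difference of their $c$-actions, up to $C_J(\diam\cV+\iota)$. Indeed, $\beta-(\tau^i)^*\beta$ is of size $O(|w|)$, vanishes over $\cU$, and is supported in a band of width $C_J$. Between the first and the last visit to that band, $\int\chi\le C_J$ by \eqref{eq:low}. In both cases the total decreases by a definite amount, which proves the claim.

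As $J\to\infty$, such arcs accumulate only on orbits of $\cN(c)$. So for $J$ large their midpoints avoid the tube. The last arc of the curve lies far beyond the tube. Thus $\beta$ is closed near the rays, the rays are orbits of $L$, and Lemma~\ref{lem:loc} applies.
\end{proof}

Reversing the direction of time, we define in the same way a function $\Phi^+$ and \emph{forward rays}. They use the class $c_2$, the form $\zeta-\beta$, and curves ending at lifts of $a_2$ in $\{\phi\ge C_1\}$. Put
\[
\Phi=\Phi^-+\Phi^+,\qquad\delta=|\bar c_1-\bar c_2| .
\]

\begin{lem}\label{lem:makelink}
If $x\mapsto\Phi(x,s_0)+(\bar c_1-\bar c_2)\cdot x$ has a strict local minimum, then there is a link from $c_1$ to $c_2$.
\end{lem}

\begin{proof}
We first show that a backward ray has points, arbitrarily far in the past, near which $\beta=0$ and $W\le v^-_{c_1}+\mathrm{const}$, with equality on the ray. This is clear if $\phi\to-\infty$ along the ray.

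Otherwise $\phi$ is bounded along the ray. By \eqref{eq:low}, the ray then lies over a compact subset of $\cU$ in the distant past. It accumulates at a lift $b$ of a point in the support of a $c_1$-minimizing measure which lies over $\cU$. This measure also has zero action for $c_1-\sigma e$, so the segment $[c_1-\sigma e,c_1]$ lies in $\cC$. By Lemma~\ref{lem:generic}(3), (W4) and Lemma~\ref{lem:cont}, the set $\cA(c_1)\subset\cA(c_1-\sigma e)$ lies over $\cU$.

Almost optimal curves from $b$ to nearby points therefore stay over $\cU$, where $\beta=0$ and the covering is trivial. This gives $W\le W(b)+\fm_{c_1}(b,\cdot)$ near $b$. The opposite inequality holds on the ray, since the ray calibrates $W$ and accumulates at $b$.

Forward rays have the symmetric property. Join a backward and a forward ray at the minimum point, and cut them at such points. We get a curve $\gamma$ on an interval $[s_-,s_+]$. The total integral of the auxiliary forms is the same for all curves $\gamma'$ near $\gamma$. So, up to a constant, \eqref{eq:link} at $\gamma'$ is at least
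\[
\Phi(\gamma'(s_0))+(c_1-c_2)\cdot\gamma'(s_0),
\]
with equality for $\gamma$. Hence $\gamma$ is a local minimizer, and every nearby minimizer passes through $\gamma(s_0)$. Two such minimizers can be spliced there into a third, which must be smooth. So they have the same velocity at $s_0$, and they coincide.
\end{proof}

\subsection{An almost minimum away from the Aubry set}

\begin{lem}\label{lem:interior}
There are $\iota,\rho>0$ and a neighborhood such that, for all $(t,\bar c_1,\bar c_2)$ in it, some ball $B(z,\rho)$ in the domain of $\Phi$ has these properties:
\begin{enumerate}
\item $\Phi(z)\le\min_{B(z,\rho)}\Phi+\delta/\rho$;
\item if $z'\in B(z,\rho)$ and $\Phi(z')\le\Phi(z)+\rho$, then the backward rays of $z'$ end at distance at least $\rho$ from $\cA(c^0)$ in phase space.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\iota,\rho\to0$ and shrinking neighborhoods. Along a subsequence, $\Phi^\pm$ converge locally uniformly to $\tau$-invariant functions $V^\pm$. In this proof we represent $c^1$ by the form $c^0+\lim\zeta$. Then $V^-$ and $-V^+$ are dominated for $c^1$, and limits of rays calibrate them.

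Let $\mathcal M$ be the set where $V^-+V^+$ is minimal. At a point of $\mathcal M$, any backward and forward limit rays join into a curve which calibrates both functions. So this curve is unique, stays in $\mathcal M$, and is an orbit of $\cN(c^1)$.

Let $v$ be dominated for $c^1-\sigma e$, and put
\[
\Theta=v-V^--\sigma\phi .
\]
The function $\Theta$ does not increase along curves calibrating $V^-$. It almost does not decrease along curves almost calibrating $v$. Loops of small action for $c^1-\sigma e$ lie over $\cU$ and lift to loops. So $\Theta$ is constant modulo $\sigma$ on the lift of each static class of $c^1-\sigma e$.

Choose a compact interval that avoids these values, and let $\mathcal Z$ be its preimage under $\Theta$. It is compact. By (W2), no half-orbit in $\mathcal M$ stays in $\mathcal Z$. By compactness, every orbit in $\mathcal M$ that meets $\mathcal Z$ runs through the whole interval in bounded time.

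We check that $\mathcal M$ meets $\mathcal Z$. Take $z_0\in\mathcal M$ with $\phi(z_0)$ large. An almost optimal curve for $\Phi^-(z_0)$, translated so as to end at $z_0$, crosses $\mathcal Z$ at a point $z_1$. After $z_1$ it stays in a bounded region. Lemma~\ref{lem:cont}, applied to $c_1+w\to c^1$, gives in the limit
\[
V^-(z_0)\ge V^-(z_1)+\fm_{c^1}(z_1,z_0).
\]
Since $V^+(z_1)\le\fm_{c^1}(z_1,z_0)+V^+(z_0)$, we get $z_1\in\mathcal M$.

The minimum points of $\Phi$ on $\mathcal Z$ therefore accumulate on $\mathcal M$. Follow the backward or the forward ray of such a point, for a bounded time, up to a point $z$ where $\Theta$ equals the midpoint of the interval. This increases $\Phi$ by at most $C\delta$, because $\Phi^-$ and $-\Phi^+$ are dominated for classes that differ by $O(\delta)$. So (1) holds far in the sequence.

The points $z'$ in (2) accumulate on $\mathcal M\cap\mathcal Z$. The ends of their rays accumulate on the part of $\cN(c^1)$ over $\mathcal Z$, which is disjoint from $\cA(c^0)$ by \eqref{eq:off}. So (2) also holds far in the sequence. This is a contradiction.
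\end{proof}

\subsection{The probability of a missing link}
Fix $\iota$ and $\rho$. Shrink the neighborhood to a product $\mathcal O\times\mathcal B\times\mathcal B$, with $\mathcal B$ a ball, on which all Aubry sets are within $\rho/8$ of $\cA(c^0)$. This is possible by Lemma~\ref{lem:cont}. From now on, constants may depend on $\iota$ and $\rho$.

\begin{prop}\label{prop:prob}
For $\bar c_1,\bar c_2\in\mathcal B\cap\mathcal Q$, the set of $t\in\mathcal O$ for which there is no link from $c_1$ to $c_2$ has measure at most $C\delta^2$.
\end{prop}

\begin{proof}
We may assume that $\delta$ is small. Let $z$ be given by Lemma~\ref{lem:interior}. Take a rational point $(x_0,s_0)$ very close to $z$, at which $\Phi\le\Phi(z)+\delta$. In $\{s=s_0\}$ consider $P$ closed balls centered at $x_0$, with equally spaced rational radii in $[\rho/10,\rho/5]$. The integer $P$ is fixed below. Minimize $\Phi+(\bar c_1-\bar c_2)\cdot x$ on each ball. If there is no link, Lemma~\ref{lem:makelink} leaves two possibilities:
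\begin{itemize}
\item[(i)] every ball has a minimum point on its boundary;
\item[(ii)] some ball has infinitely many minimum points.
\end{itemize}

Consider (i). We get points $z_1,\dots,z_P$, at mutual distances at least $\rho/20P$, where $\Phi\le\Phi(z)+C\delta$. Choose a ball $B'$ from a fixed finite family, with $B(z,\rho/3)\subset B'\subset B(z,\rho)$. Put $f(t)=\min_{B'}\Phi$.

Let $\gamma_i$ be the union of almost optimal curves for $\Phi^-(z_i)$ and $\Phi^+(z_i)$. It is a $C\delta$-minimizer for the problem defining $f$. Its first half ends at a phase point $Z_i$ at distance at least $3\rho/4$ from $\cA(c^0)$.

The two halves have bounded $c_1$- and $c_2$-actions. By Lemma~\ref{lem:strict} at $c^0$, the curve $\gamma_i$ spends a bounded time at distance more than $\rho/4$ from $\cA(c^0)$. Take neighborhoods of the $Z_l$ which are small compared with $\rho/P$. Each visit to one of them uses a definite amount of that time, and visits to different ones are at least half a period apart. So $\gamma_i$ visits at most $C'$ of these neighborhoods, where $C'$ does not depend on $P$.

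Take $P=3(2C'+1)$. Then we can select three indices, which we relabel $0,1,2$, such that none of the three curves visits the neighborhoods of the other two. Choose local probes $g_1,g_2$, from a fixed finite family, supported in the neighborhoods of $Z_1,Z_2$ and bounded below near these points. The actions of $\gamma_0,\gamma_1,\gamma_2$ are bounded in $C^2$ as functions of $(t_1,t_2)$. Their gradients are $0$, $(b_1,0)$ and $(0,b_2)$, with $|b_i|$ bounded below.

As $(t_1,t_2)$ varies with $t\in\mathcal O$, the minimizing measures over $\bar c_1$ and $\bar c_2$ avoid the supports of $g_1$ and $g_2$. Hence these measures do not change, and neither do $c_1,c_2,a_1,a_2$. The $\gamma_i$ thus remain competitors. Lemma~\ref{lem:ties} with $p=2$ bounds the measure of (i) by $C\delta^2$.

In case (ii), pick $P$ distinct minimum points. Apply the same argument, with $f$ the minimum over that ball of $\Phi+(\bar c_1-\bar c_2)\cdot x$. The error in Lemma~\ref{lem:ties} can now be taken arbitrarily small. There are countably many balls, and countably many rational lower bounds for the separation of the points. So (ii) has measure zero.
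\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soft}]
Divide the segment between two points of $\mathcal B\cap\mathcal Q$ into $N$ equal parts. The set of $t\in\mathcal O$ for which one of the $N$ links is missing has measure at most $C/N$. So, for almost every $t\in\mathcal O$, all classes over $\mathcal B$ are good. Countably many of the sets $\mathcal O\times\mathcal B$ cover all the pairs $(t^0,\bar c^0)$ considered in \S\ref{ss:setting}.
\end{proof}

\section{Slow systems along the path: proof of Theorem \ref{thm:path}}\label{sec:slow}

\subsection{Scales, resonances and probes}
On the arc $Y_j$ we will have $|y|\asymp\eps=2^{-j/2}$. Put
\[
K=\eps^{-1/d},\qquad\mu=\eps^{r/2}K^{-r},\qquad M=\eps^{-\vartheta}.
\]
Here $K$ is the order of the first resonances at this scale, and $\mu$ is the size allowed for their harmonics by \eqref{eq:fam2}.

We choose a large $b_1$, then a larger $b_2$, and finally a small $\vartheta>0$, all depending only on $r$ and $d$. In expressions $M^C$, the exponent depends only on $r,d$ when the lattice considered has rank one. It may also depend on $b_1$ when a lattice of rank two is involved. All statements are for $j$ large, and we write $k=k_j$.

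\begin{lem}\label{lem:arith}
There are $A=A(d)\ge8$ and a path made of arcs $Y_j\subset S_{k_j}$, with $k_j$ primitive, such that:
\begin{enumerate}
\item $|k|\le KM^{d+1}$, and every $m\in\Z^d\setminus0$ with $m\cdot\nu(y)=0$ for some $y\in Y_j$ satisfies $|m|\ge K/M$.
\item $Y_j$ contains at most $M^C$ \emph{junctions} $y_*$, including its endpoints. Each has a saturated lattice $\Lambda\ni k$ of rank two, orthogonal to $\nu(y_*)$, with a basis of norm at most $KM^{b_1}$. At an endpoint, $\Lambda$ contains the vectors of both adjacent arcs. The plane $\cP=y_*+\bar\Pi$ contains a rational point. Moreover $|m\cdot\nu(y)|\ge\eps^A$ whenever $m\notin\Lambda$, $|m|\le1/\eps$ and $|y-y_*|\le\eps^{A/2}$.
\item For each $y\in Y_j$, either $|m\cdot\nu(y)|\ge\eps^A$ for all $m\notin\Z k$ with $|m|\le KM^{b_1}$, or the arc near $y$ lies in the plane of a junction with $|y-y_*|\le\eps^{A/2}$.
\end{enumerate}
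\end{lem}

The proof is in Appendix~\ref{app:path}. We take $r_0=12(A+1)$. Since $d\ge3$, this gives
\begin{equation}\label{eq:r0}
K\sqrt\mu\le\eps^{A+1},\qquad\eps^{r/2-A}\le\eps\sqrt\mu .
\end{equation}

Let $\Lambda$ be $\Z k$ or the lattice of a junction, and let $q\in\{1,2\}$ be its rank. Let $\varphi\in\T^q$ be the slow angles given by a reduced basis $e_1,\dots,e_q$. For each small dyadic $\varrho$, and each $\varphi_0$ in a $\varrho/10$-net of $\T^q$, we add the probe
\begin{equation}\label{eq:probe}
\mu M^{-C}\varrho^{r+3}\,\psi\bigl((\varphi-\varphi_0)/\varrho\bigr)\,\psi_0(y/\eps).
\end{equation}
Here $\psi\ge0$ is supported in the unit ball and equals one on the ball of radius $1/2$. The cutoff $\psi_0$ equals one near $Y_j/\eps$. For a suitable $C$, the sum in the definition of a system of probes is at most $1/M$ on each arc. So it converges.

\subsection{Comparison with a mechanical system}
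Let $b=b_q$ and $\eta=M^{-b}$. We call $(y_0,\Lambda)$ \emph{admissible} if $\nu=\nu(y_0)$ is orthogonal to $\Lambda$ and, with $m$ ranging over the vectors of $\Z^d\setminus\Lambda$ of norm at most $KM^b$,
\[
\min_m|m\cdot\nu|\ge K\sqrt\mu/\eta,\qquad\sum_m\frac{\eps^{r/2}|m|^{1-r}}{|m\cdot\nu|}\le\eta\sqrt\mu .
\]
By \eqref{eq:r0}, junctions are admissible. For $y\in Y_j$ in the plane of a junction, and $m\in\Lambda\setminus\Z k$, convexity of $h$ gives $|m\cdot\nu(y)|\ge KM^{-C}|y-y_*|$. Also $\sum_{m\in\Lambda\setminus0}\eps^{r/2}|m|^{1-r}\le K\mu M^C$. Therefore
\begin{equation}\label{eq:adm}
\begin{gathered}
(y,\Z k)\text{ is admissible for every }y\in Y_j,\text{ unless the arc near }y\\
\text{lies in the plane of a junction and }|y-y_*|\le\sqrt\mu M^C .
\end{gathered}
\end{equation}

Let $V(\varphi)$ be the part of the Fourier series of $R_t(\cdot,y_0)$ supported on $\Lambda$. Put
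\[
Z=(\max V-V)/\mu\ge0 .
\]
By \eqref{eq:fam2} and Lemma~\ref{lem:arith}(1), $\|Z\|_{C^2}\le M^C$. Let $Q=D^2h(y_0)$, and let $\|\cdot\|$ be the norm on $\R^q$ whose matrix is the inverse of $(K^{-2}Q\bar e_i\cdot\bar e_l)_{i,l}$. It is within a factor $M^C$ of the Euclidean norm. For $E>0$, a curve $\sigma$ in $\T^q$ has \emph{Jacobi length}
\[
\ell(\sigma)=\int_\sigma\sqrt{2(E+Z)}\,\|d\varphi\| .
\]
The word ``length'' alone means Euclidean length. The \emph{slow time} is $K\sqrt\mu\,s$, and we measure actions in the unit $\sqrt\mu/K$.

\begin{lem}\label{lem:model}
Let $(y_0,\Lambda)$ be admissible. Let $c\in\cC$ with $\bar c\in y_0+\bar\Pi$ and $|\bar c-y_0|\le\sqrt\mu M^C$. There are $E\in(0,M^C]$ and $\xi\in\R^q$ with $|\xi|\le M^C$, where $\xi=0$ if $\bar c=y_0$, such that the following holds. For each dominated $v$ there is a function $\bar v$ on $\T^q$, of oscillation at most $M^C$, whose \emph{defect}
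\[
\df(\sigma)=\ell(\sigma)-\xi\cdot\Delta\varphi-\Delta\bar v
\]
has these properties.
\begin{enumerate}
\item Every curve has defect at least $-M^C\eta$. A segment of length $l$ has defect at most $M^C(l+\eta)$.
\item Let $\gamma$ be a localized orbit segment of slow duration $T$, with $A_c-\Delta v\le\eta$. Then $\varphi\circ\gamma$ has length at most $M^C(1+T)$ and defect at most $M^C\eta(1+T)$. In slow time,
\[
\int_\gamma Z\le\xi\cdot\Delta\varphi+M^C(1+\eta T).
\]
\end{enumerate}
At a junction, the assumption on $c$ holds on the fibres of the exceptional points in \eqref{eq:adm}.
\end{lem}

\begin{proof}
By Jackson's theorem, $R_t(\cdot,y_0)$ is within $C\eta\mu$ of a trigonometric polynomial of degree $KM^b$ with coefficients $O(\eps^{r/2}|m|^{-r})$. Solve the cohomological equation for its harmonics outside $\Lambda$. This gives a function $u$ with
\[
|\nabla u|\le C\eta\sqrt\mu,\qquad\nu\cdot\nabla u+R_t(\cdot,y_0)=V+O(\eta\mu).
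\]
By \eqref{eq:fam1}, \eqref{eq:fam2} and \eqref{eq:r0}, for $|p|\le\eps^{3/2}$,
\begin{equation}\label{eq:avg}
\partial_su+G_t(\theta,y_0+\partial_xu+p)=h(y_0+p)+V+O\bigl(\eta(|p|^2+\mu)\bigr).
\end{equation}
The number $\alpha(y_0+p)$ lies between the minimum and the maximum in $\theta$ of the left side. Together with the convexity of $h$, this proves the last assertion.

Write
\[
c=(y_0,-h(y_0))+\frac{\sqrt\mu}K\sum_i\xi_ie_i-(0,\max V+\mu E_0).
\]
Then $|\xi|,|E_0|\le M^C$. Put $\dot x=\bar\nu+\sqrt\mu\,\omega$. The Legendre transform of \eqref{eq:avg} gives, for curves with $|\dot x-\bar\nu|\le C\eps^2$, in slow time and in our unit,
\begin{equation}\label{eq:act}
A_c-\Delta u=\int\Bigl(\tfrac12Q^{-1}\omega\cdot\omega+Z+E_0+O\bigl(\eta(1+|\omega|^2)\bigr)\Bigr)-\xi\cdot\Delta\varphi .
\end{equation}
The slow velocity $\varphi'$ satisfies $\|\varphi'\|^2\le Q^{-1}\omega\cdot\omega$, and each slow curve has a lift for which equality holds. Testing with a constant slow curve at a zero of $Z$ gives $E_0\ge-C\eta$. We set $E=E_0+M^C\eta$, with $C$ large.

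Next we show that $v-u$ is within $M^C\eta$ of a function $\bar v(\varphi)$. We use the flatness theorem \cite{KL}: if a convex body has width at least a dimensional constant with respect to every non-zero vector of the dual lattice, then each of its translates contains a lattice point. We apply it in $\Lambda^\perp$, to the lattice $\Z^d\cap\Lambda^\perp$ and the body
\[
\{s\nu:T_0\le s\le C_2T_0\}+B(0,C_2\eta/K),\qquad T_0=\eta/(K\sqrt\mu).
\]
A non-zero dual vector is the projection of some $m\notin\Lambda$. If this projection has norm at least $KM^b/2$, the width is at least $C_2$. Otherwise $m$ can be reduced modulo $\Lambda$ to norm at most $KM^b$, and the width is at least $C_2-1$ by admissibility.

So, for $C_2$ large, any two points with the same $\varphi$ are joined by a straight segment of slow duration $O(\eta)$, with $\varphi$ constant and $\omega$ bounded. Domination and \eqref{eq:act} then give $\bar v$.

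For (1), parametrize $\sigma$ so that $\frac12\|\varphi'\|^2=E+Z$, lift it, and use domination. The choice of $E$ absorbs the error in \eqref{eq:act}. The bound for a segment, and the bound on the oscillation of $\bar v$, follow by applying this to the reversed segment.

For (2), formula \eqref{eq:act} first gives $\int|\omega|^2\le M^C(1+T)$. It then gives the other two bounds, because $\ell\le\int(\frac12\|\varphi'\|^2+Z+E)$.
\end{proof}

\subsection{Typical slow systems}
Below, $\delta=M^{-i}$, where $i$ is fixed and sufficiently large. Only finitely many values of $i$ are used. They are chosen before $b_q$, so we can assume that $\eta\le\delta^{10}$. We say that a property holds \emph{typically} if it fails on $Y_j$ with probability $O(1/M)$. By the Borel--Cantelli lemma, it then holds almost surely for all large $j$.

\begin{lem}\label{lem:points}
There are $p$ and $a_0$ such that, typically, $\{Z\le\delta\}$ is covered by $p$ balls of radius $\delta^{1/a_0}$. This holds for all pairs $(y_0,\Z k)$ with $y_0\in Y_j$, and for all junctions. The exponent $a_0$ depends only on $r$.
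\end{lem}

\begin{proof}
Otherwise the set contains $p+1$ points at mutual distances at least $\varrho=\delta^{1/a_0}$. Take probes \eqref{eq:probe} of width about $\varrho/4$ at $p$ of these points. There are $O(\varrho^{-2p})$ choices.

Apply Lemma~\ref{lem:ties} to $f=-\max V/\mu$. The matrix is diagonal, with entries at least $M^{-C}\varrho^{r+3}$ in absolute value. For fixed $y_0$, and with $2\delta$ in place of $\delta$, the probability is at most $(M^C\varrho^{-2r-8}\delta)^p\le\delta^{p/2}$. It suffices to consider the junctions and an $\eps^r$-net of points $y_0$. We take $p$ large in terms of $\vartheta$.
\end{proof}

The size of $p$ affects only multiplicative constants. Fix a first level $\delta_0=M^{-C}$ to which the lemma applies. Enlarge the corresponding balls to a finite union $D$ of open balls with disjoint closures, whose radii tend to zero with $\eps$. Since $Z>\delta_0$ outside $D$, curves in $\R^q$ satisfy
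\begin{equation}\label{eq:diam}
\ell(\sigma)\ge M^{-C}(\diam\sigma-1).
\end{equation}

We will often \emph{shorten} a curve with respect to a finite family of balls. This means that we take the first ball it meets, replace the arc between its first and last visits to that ball by a segment, and continue from there. Each ball is used at most once.

Now consider a junction. Write $k=k'e_1+k''e_2$, and put $\mathsf h=(-k'',k')$. Then $|\mathsf h|\le M^C$. The annulus $\mathbb A=\R^2/\Z\mathsf h$ has the \emph{height} function $k'\varphi_1+k''\varphi_2=k\cdot\theta$. A \emph{loop} is a closed curve of class $\pm\mathsf h$. Let $\ell_*\le M^C$ be the least Jacobi length of a loop.

\begin{lem}\label{lem:curves}
For each $a\ge1$ there are $p$ and $a'$ such that the following typically holds, with $\varrho=\delta^{1/a'}$, at all junctions and for all $E\in(0,M^C]$ and $|\xi|\le M^C$.

Consider the problem of minimizing $\ell$ over loops, or that of minimizing $\ell-\xi\cdot\Delta\varphi$ over curves in $\mathbb A$ between two given points at distance at most $M^C$. Then there are no $\delta$-minimizers $\sigma_0,\dots,\sigma_p$ of length at most $\delta^{-a}$, with points $x_i\in\sigma_i$ for $1\le i\le p$, such that in $\T^2$:
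\begin{itemize}
\item $Z(x_i)\ge\varrho$, and $x_i$ is at distance at least $\varrho$ from $\sigma_0,\dots,\sigma_{i-1}$;
\item each curve has length at most $1/\varrho$ inside each ball $B(x_i,\varrho^2)$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $\varrho$ is smaller than the relevant powers $M^{-C}$. Take a probe \eqref{eq:probe} of width about $\varrho^2/2$ at each $x_i$. On its support $Z\ge\varrho/2$. There are at most $\varrho^{-5p}$ choices. Fix one, and fix the other coordinates of $t$.

We have $E+Z=E'-V/\mu$, where $E'=E+\max V/\mu$ ranges in an interval of length $M^C$. Round $E'$ upwards, and round $\xi$ and the endpoints, at precision $\delta^{2a+3}$. The $\sigma_i$ become $C\delta$-minimizers, among curves of length at most $2\delta^{-a}$, for one of at most $\delta^{-Ca}$ problems.

The Jacobi length of a fixed curve is concave in $t$ on the set where $E'\ge\max V/\mu$. The gradient for $\sigma_0$ vanishes. The gradients for $\sigma_1,\dots,\sigma_p$ form a triangular matrix, with entries at most $\varrho^{-2}$ and diagonal entries at least $\varrho^C$ in absolute value. Its least singular value is at least $\varrho^{Cp}$. By Lemma~\ref{lem:ties}, the total probability is at most
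\[
M^C\delta^{-Ca}(\varrho^{-Cp}\delta)^p .
\]
Choose $p$ large in terms of $a$, and then $a'$ large in terms of $p$.
\end{proof}

Let $\cS(\delta)\subset\T^2$ be the union of $\{Z\le\delta\}$ and of all loops with $\ell\le\ell_*+\delta$.

\begin{cor}\label{cor:loops}
There is $a_1\ge a_0$ such that typically, for all $E$, the set $\cS(\delta)$ lies within $\delta^{1/a_1}$ of a bounded number of points and a bounded, non-zero number of loops. These loops have $\ell\le\ell_*+2\delta$ and length at most $\delta^{-a_1}$.
\end{cor}

\begin{proof}
Cover $\{Z\le\delta^{2a_0}\}$ by balls of radius $\delta^2$. Lift a loop with $\ell\le\ell_*+\delta$ to $\R^2$. By \eqref{eq:diam} it meets at most $M^C$ lifts of these balls. Shorten it with respect to them. The new loop has $\ell\le\ell_*+2\delta$ and length at most $M^C\delta^{-a_0}$.

The removed arcs have Jacobi length at most $2\delta$. Since $|\nabla Z|\le M^C$, they lie in $\{Z\le\sqrt\delta\}$.

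The new loops have length at most $M^C\varrho^{-1/2}$ in $\{Z\ge\varrho/2\}$. Select them one at a time and apply Lemma~\ref{lem:curves}. It shows that, outside $\{Z\le\varrho\}$, they all lie within $\varrho$ of $p$ of them. Finally, apply Lemma~\ref{lem:points} to $\{Z\le\varrho\}$.
\end{proof}

\subsection{Flats at the center of a resonance}

\begin{prop}\label{prop:center}
Typically the following holds for every admissible pair $(y_0,\Lambda)$ as in Lemma~\ref{lem:points}. The class $c\in\cC$ over $y_0$ satisfies $\varphi(\cA(c))\subset D$, and $\cC$ contains a neighborhood of $c$ in $c+\Pi$.
\end{prop}

\begin{proof}
Here $\xi=0$. Let $\theta_0$ lie in the projected Aubry set, and suppose that $Z(\varphi(\theta_0))>\delta_0$. There is a very long minimizing curve from $\theta_0$ to itself with action at most $\eta$. It is localized, and Lemma~\ref{lem:model}(2) applies to all its arcs.

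Take $\delta$ much smaller than $\delta_0$. The arcs that avoid $\{Z\le\delta\}$ have slow duration at most $M^C/\delta$. Shorten the projected curve with respect to the balls of Lemma~\ref{lem:points}. We get a closed curve through $\varphi(\theta_0)$ which meets one of these balls and satisfies
\[
\ell=\df\le M^C\delta^{1/a_0}.
\]
But going from $\{Z>\delta_0\}$ to $\{Z\le\delta_0/2\}$ takes Jacobi length at least $M^{-C}\delta_0^{3/2}$. This is a contradiction.

The classes in $\Pi$ vanish on $\varphi^{-1}(D)$. By Lemma~\ref{lem:strict}, $\cK$ contains a neighborhood of $c$ in $c+\Pi$. Since $c\in\partial\cK$ and $\cK$ is convex, this neighborhood lies in $\cC$.
\end{proof}

So the plane of each junction is regular, and Theorem~\ref{thm:path}(1) holds. Moreover, a fibre can be a point only at the exceptional points of \eqref{eq:adm}. The next proposition therefore completes the proof of Theorem~\ref{thm:path}.

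\subsection{A hole in the Ma\~n\'e set}

\begin{prop}\label{prop:hole}
Typically, if the fibre of an exceptional point in \eqref{eq:adm} is a single class $c$, then \eqref{eq:hole} holds.
\end{prop}

\begin{proof}
We use Lemma~\ref{lem:model} at the junction. Applying its part (1) to iterated loops gives
\[
\Xi:=\ell_*-|\xi\cdot\mathsf h|\ge0 .
\]
We also use Hopf's chord theorem \cite{Ho}: a plane curve with displacement $u$ has, for each integer $N\ge1$, an arc with displacement $\pm u/N$. By removing such arcs repeatedly, one splits any closed rectifiable curve in $\mathbb A$ into loops and a null-homotopic curve. In particular, a closed curve of class $N\mathsf h$ has $\ell\ge|N|\ell_*$.

Take levels $\delta\ll\delta_1\ll\delta_0$, and put $\varrho=\delta^{1/a_1}$.

\smallskip\noindent\textit{Step 1: long segments meet $\cS(\delta)$.} Let $1\le N\le1/\delta$. Consider an orbit segment as in Lemma~\ref{lem:model}(2), of slow duration $N\delta^{-3}$, along which the height varies by at most $N$. We claim that if it avoids $\{Z\le\delta\}$, then it meets a loop of $\cS(\delta)$ and $\Xi\le\delta$.

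The bound on $\int Z$ gives
\[
\Delta\varphi=N'\mathsf h+O(M^CN),\qquad|N'|\ge M^{-C}N\delta^{-2}.
\]
By the chord theorem, some arc has displacement $\pm\mathsf h+O(M^C\delta^2)$. Close it by a segment. The resulting loop has defect at most $\delta$. So its Jacobi length is at most $|\xi\cdot\mathsf h|+\delta$, which proves the claim.

\smallskip\noindent\textit{Step 2: $\Xi\le M^C\varrho$.} Suppose that $\Xi>\delta$, and let $N=\lfloor1/\varrho\rfloor$. Since the fibre is a point, $c\pm\iota k\notin\cK$ for all $\iota>0$. Lemma~\ref{lem:cross} gives two orbit segments as in Lemma~\ref{lem:model}(2) which cross a band of height $N$ in opposite directions.

Shorten their projections to $\mathbb A$ with respect to the $O(N)$ lifts of the balls covering $\{Z\le\delta\}$. By Step 1, the remaining arcs have slow duration at most $N\delta^{-3}$. So the two new curves have defect at most $M^C$.

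Join them by two segments of length at most $M^C$. We get a closed curve, of some class $N'\mathsf h$, with
\[
|N'|\ell_*\le\ell\le|N'|\,|\xi\cdot\mathsf h|+M^C .
\]
By \eqref{eq:diam}, $|N'|\ge M^{-C}N$. Hence $\Xi\le M^C/N$, as required.

\smallskip\noindent\textit{Step 3: reduction to finitely many endpoints.} We call \emph{clusters} the lifts to $\mathbb A$ of the $\varrho$-neighborhoods of the points and loops in Corollary~\ref{cor:loops}. Choose a base point in each cluster. By Step 2, the suitably oriented loops have defect at most $M^C\varrho$. So any point of a cluster is joined to any other, within the cluster, by a curve of defect at most $M^C\varrho$ and length at most $2\delta^{-a_1}$.

Let $x\in\varphi(\cN(c))$, and choose $v$ calibrated by the corresponding orbit. Follow this orbit in $\mathbb A$, forwards and backwards, until it meets a cluster. The lifted loops separate $\mathbb A$, so the orbit stays in a band of height $M^C$. By Step 1 it reaches a cluster within slow time $M^C\delta^{-3}$. Extend it to the base points.

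We obtain a curve $\sigma_x$ through $x$, contained in a band of height $M^C$. It has length at most $\delta^{-a_1-4}$ and defect at most $M^C\varrho$. By Lemma~\ref{lem:model}(1), it is a $\sqrt\varrho$-minimizer of $\ell-\xi\cdot\Delta\varphi$ between its endpoints. There are at most $M^C$ possible pairs of endpoints.

\smallskip\noindent\textit{Step 4: the curves $\sigma_x$ do not fill a disk.} The loops in Corollary~\ref{cor:loops} have length at most $M^C$ outside $D$. So there is a disk $B\subset\T^2$ of radius $\delta_1^2$ which is disjoint from $\cS(\delta_1)\cup\overline D$.

Consider the arc of $\sigma_x$ between its first and last visits to one lift of $B$, and close it by a segment. The closed curve has $\ell-\xi\cdot\Delta\varphi\le\delta_1$. Split it into loops and a null-homotopic curve. Each piece has $\ell-\xi\cdot\Delta\varphi\ge0$. Hence the loops lie in $\cS(\delta_1)$ and miss $B$, while the null-homotopic piece has $\ell\le\delta_1$. Since $Z\ge\delta_1$ on $B$, the arc has length at most one in $B$. Summing over the lifts, $\sigma_x$ has length at most $M^C$ in $B$.

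Suppose that $B\subset\varphi(\cN(c))$. Apply Lemma~\ref{lem:curves}, with tolerance $\sqrt\varrho$, to each pair of endpoints. Its resolution $\varrho'$ is a fixed positive power of $\delta$. We find that the concentric disk of half the radius lies within $\varrho'$ of at most $M^C$ of the curves $\sigma_x$. Its area is then at most $M^C\varrho'$. This is smaller than $\delta_1^4/4$ when $\delta$ is a high enough power of $\delta_1$, a contradiction.
\end{proof}

\appendix

\section{Four lemmas on minimizers}

\begin{lem}\label{lem:loc}
Let $c\in\cC$ and $\eps=|\bar c|$. An orbit segment of duration at least $\eps^{-6}$ with $A_c\le1/\eps$ is localized.
\end{lem}

\begin{proof}
We have $|G_t-h|\le C\eps^{r/2}+C|y-\bar c|^2$ everywhere. So the integrand of $A_c$ is at least $C^{-1}|\dot x-\nabla h(\bar c)|^2-C\eps^{r/2}$. By (W1), every arc has action at most $2/\eps$. Hence every arc of duration $\eps^{-6}$ contains a point where $|y-\bar c|\le C\eps^{5/2}$. Finally, $|\dot y|\le C\eps^{r/2}$ as long as $|y|\le2\eps$.
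\end{proof}

\begin{lem}\label{lem:cont}
Let $c\in\cC$ have finitely many static classes. Let $L_j\to L$ in $C^2_{\rm loc}$ be Tonelli Lagrangians with uniform convexity and quadratic growth. Let $c_j\to c$ with $c_j\in\cK(L_j)$. Then $\fm_{c_j}\to\fm_c$ uniformly, and the sets $\cA(c_j)$ accumulate only on $\cA(c)$.
\end{lem}

\begin{proof}
Clearly $\limsup\fm_{c_j}\le\fm_c$. Let there be $N$ static classes. Given $\kappa>0$, surround each of them by an open set on which $\fm_c(\theta,\theta')+\fm_c(\theta',\theta)\le\kappa$.

Take an almost optimal minimizer for $\fm_{c_j}$. Cut out, successively, the arcs between its first and last visits to these sets. An arc from $\theta$ to $\theta'$ that is cut out has action at least
\[
-\fm_{c_j}(\theta',\theta)\ge\fm_c(\theta,\theta')-\kappa-o(1).
\]
At most $N+1$ arcs remain. They have bounded action and avoid a neighborhood of the Aubry set. Their durations are bounded, since otherwise averaging would give a minimizing measure outside $\cA(c)$. So their actions for $(L_j,c_j)$ and for $(L,c)$ differ by $o(1)$. Hence $\liminf\fm_{c_j}\ge\fm_c-N\kappa$.

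The identity defining the Aubry set now passes to the limit.
\end{proof}

\begin{lem}\label{lem:strict}
Let $c^\circ\in\cK_{t^0}$ be an interior point, or have finitely many static classes. Let $\Pi$ be a space of classes that vanish on a neighborhood of the projection of $\cA(c^\circ)$. Let $\chi(\theta,\dot x)\ge0$ vanish near $\cA(c^\circ)$, and suppose that $L-\kappa\chi$ is Tonelli for small $\kappa$.

Then there is $\kappa>0$ with the following property. If $(t,c')$ is near $(t^0,c^\circ)$ and $c'+\Pi$ meets $\cK_t$, then $A_{c'}\ge\kappa\int\chi-C$ on all curves. In particular $c'\in\cK_t$.
\end{lem}

\begin{proof}
By (W1), it suffices to show that $c'\in\cK(L_t-\kappa\chi)$. This is clear if $c^\circ$ is an interior point.

Otherwise, let $c''=c'+(0,\lambda)$ lie on the boundary of that set. By Lemma~\ref{lem:cont}, a minimizing measure for $c''$ is supported near $\cA(c^\circ)$. So $\chi$ vanishes on its support, and its rotation vector is orthogonal to $\Pi$. Its $c'$-action is therefore non-negative. Since its $c''$-action is zero, $\lambda\ge0$.
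\end{proof}

\begin{lem}\label{lem:cross}
Let $c\in\cC$ and $e\in\Z^d$, and suppose that $c+\iota e\notin\cK$ for all $\iota>0$. Let $v$ be dominated and $N>0$. Then there are localized orbit segments along which $e\cdot\theta$ increases by $N$ and stays between its end values, and for which $A_c-\Delta v$ is arbitrarily small.
\end{lem}

\begin{proof}
Take an ergodic minimizing measure for the class of $\cC$ over $\bar c+\iota\bar e$, with rotation vector $\rho\in\R^d$. Its mean $c$-action is non-negative and less than $\iota\,e\cdot\rho$. Cut a generic orbit into consecutive arcs with $e\cdot\Delta\theta=N$. One of them has $A_c-\Delta v\le2\iota N$. Pass to a suitable subarc, and take $\iota$ small.
\end{proof}

\section{The resonant path: proof of Lemma \ref{lem:arith}}\label{app:path}

We use the coordinate $\varpi=\nabla h(y)-\nabla h(0)$, in which resonances are affine hyperplanes. Choose a zigzag in the cone $D^2h(0)\Gamma$, with vertices satisfying $\varpi_{j+2}=\varpi_j/2$ and with no two consecutive sides parallel. Choose hyperplanes through its sides, with the same self-similarity, such that consecutive ones are transverse.

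In the variable $\varpi/\eps$, the coefficients of the resonance $m$ form the vector
\[
\bigl(\bar m/K,\ m\cdot\nu(0)/\eps K\bigr).
\]
These vectors form a lattice of covolume one. By the Roth condition, it has no non-zero vector shorter than $C/M$. This gives the lower bound in (1). By Minkowski's second theorem, the lattice is $CM^{d-1}$-dense. So the $j$-th hyperplane is approximated, within $O(1/M)$ in the rescaled variable, by a resonance $k_j$ with $|k_j|\le CKM^d$.

Choose new vertices in $S_{k_j}\cap S_{k_{j+1}}$ near the old ones, and a point of $S_{k_j}$ near the middle of each side. Join these points by segments. There are $O(\eps^{-d})$ integer vectors of norm at most $1/\eps$. Any two or three independent ones span a parallelepiped of volume at least one, so the angles between the subspaces they define are bounded below by fixed powers of $\eps$.

Choose the vertices, and then the middle points, uniformly at random in balls whose radii are small fixed multiples of $\eps$. By a union bound, there is $A'=A'(d)$ such that, with positive probability, the following hold for vectors of norm at most $1/\eps$:
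\begin{itemize}
\item at each chosen point, $|m\cdot\nu|\ge\eps^{A'}$ unless $m$ is in the span of the resonances imposed there;
\item at no point of the segments do two vectors that are independent modulo $k_j$ both satisfy $|m\cdot\nu|<\eps^{A'}$.
\end{itemize}
The second condition only asks a segment with a random endpoint to avoid thin neighborhoods of subspaces of codimension two in $S_{k_j}$. These subspaces are at a polynomial distance from the other endpoint.

Let the junctions be the vertices, together with the points where the segments cross a resonance of order at most $KM^{b_1}$. Counting points of the rescaled lattice, there are at most $(CM^{b_1+1})^d$ junctions on each arc. Let $A=4A'+8$. Each function $m\cdot\nu$ is affine along a segment. So the first alternative of (3) holds outside the $\eps^{A-A'}$-neighborhoods of the junctions. The last inequality of (2) holds in their $2\eps^{A/2}$-neighborhoods.

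Finally, we modify the path in these neighborhoods. Complete $k$ to a basis $k,k^*$ of $\Lambda$. By convexity of $h$, the manifold $S_k\cap S_{k^*}$ is transverse to $\bar\Pi$. So an arbitrarily small move of $y_*$ along it puts a rational point in $\cP=y_*+\bar\Pi$.

Along the curve $S_k\cap\cP$, the function $k^*\cdot\nu$ has derivative at least $\eps$ in absolute value. We let the path follow this curve while $|k^*\cdot\nu|\le\eps^A$. We join its ends to the original segments inside the convex sets $S_k\cap\{\pm k^*\cdot\nu\ge\eps^A\}$. On $S_k$ we have $|m\cdot\nu|\ge|k^*\cdot\nu|$ for all $m\in\Lambda\setminus\Z k$. So (3) holds along the new path. \qed

\begin{thebibliography}{FPSS}

\bibitem[Be1]{Be02} P. Bernard, \emph{Connecting orbits of time dependent Lagrangian systems}, Ann. Inst. Fourier 52 (2002).

\bibitem[Be2]{Be08} P. Bernard, \emph{The dynamics of pseudographs in convex Hamiltonian systems}, J. Amer. Math. Soc. 21 (2008).

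\bibitem[Be3]{Be10} P. Bernard, \emph{On the Conley decomposition of Mather sets}, Rev. Mat. Iberoam. 26 (2010).

\bibitem[BC]{BC} P. Bernard and G. Contreras, \emph{A generic property of families of Lagrangian systems}, Ann. of Math. 167 (2008).

\bibitem[BKZ]{BKZ} P. Bernard, V. Kaloshin and K. Zhang, \emph{Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders}, Acta Math. 217 (2016).

\bibitem[Ch]{Ch} C.-Q. Cheng, \emph{The genericity of Arnold diffusion in nearly integrable Hamiltonian systems}, arXiv:1801.02921.

\bibitem[CX]{CX} C.-Q. Cheng and J. Xue, \emph{Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom}, arXiv:1503.04153.

\bibitem[CY]{CY} C.-Q. Cheng and J. Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004).

\bibitem[Do]{Do} R. Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

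\bibitem[DLC]{DLC} R. Douady and P. Le Calvez, \emph{Exemple de point fixe elliptique non topologiquement stable en dimension 4}, C. R. Acad. Sci. Paris 296 (1983).

\bibitem[Fa]{Fa} B. Fayad, \emph{Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. 36 (2023).

\bibitem[FMS]{FMS} B. Fayad, J.-P. Marco and D. Sauzin, \emph{Attracted by an elliptic fixed point}, arXiv:1712.03001.

\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina and T. M. Seara, \emph{On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.

\bibitem[GK]{GK} M. Guardia and V. Kaloshin, \emph{Orbits of nearly integrable systems accumulating to KAM tori}, arXiv:1412.7088.

\bibitem[Ho]{Ho} H. Hopf, \emph{\"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege}, Comment. Math. Helv. 9 (1937).

\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

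\bibitem[KMV]{KMV} V. Kaloshin, J. N. Mather and E. Valdinoci, \emph{Instability of resonant totally elliptic points of symplectic maps in dimension 4}, Ast\'erisque 297 (2004), 79--116.

\bibitem[KZ]{KZ} V. Kaloshin and K. Zhang, \emph{Arnold diffusion for smooth systems of two and a half degrees of freedom}, Ann. of Math. Studies 208, Princeton University Press, 2020.

\bibitem[KL]{KL} R. Kannan and L. Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. 128 (1988).

\bibitem[Ma\~n]{Man} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).

\bibitem[Mar]{Mar} J.-P. Marco, \emph{Arnold diffusion for cusp-generic nearly integrable convex systems on $\mathbb A^3$}, arXiv:1602.02403.

\bibitem[Mas]{Mas} D. Massart, \emph{Subsolutions of time-periodic Hamilton--Jacobi equations}, Ergodic Theory Dynam. Systems 27 (2007).

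\bibitem[Mat]{Mat} J. N. Mather, \emph{Variational construction of connecting orbits}, Ann. Inst. Fourier 43 (1993).

\end{thebibliography}

\end{document}
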